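\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}

\begin{document}
\title{Moments of random multiplicative functions and integers with equal sums and equal products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a Steinhaus random multiplicative function. The mean of $|\sum_{n\le N}f(n)e(n\theta)|^{2s}$ over $f$ and $\theta$ counts the solutions in $[1,N]$ of
\[
n_1+\cdots+n_s=m_1+\cdots+m_s,\qquad n_1\cdots n_s=m_1\cdots m_s .
\]
For every $s\ge5$ we prove an asymptotic formula, with a power saving, for the number of solutions in which no $n_i$ equals any $m_j$. The main term has order $N^{s-1}(\log N)^{(s-1)^2}$. An analogous formula holds for any system of power sums once $s$ is large. We also show that there are $O(N^{s-1+\eps})$ non-diagonal solutions for every $s$, and that the moments stay Gaussian for $s\le c\sqrt{\log N/\log\log N}$, which is the optimal range up to the constant.
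\end{abstract}

\section{Introduction}

A Steinhaus random multiplicative function $f$ is a completely multiplicative function whose values at the primes are independent and uniform on the unit circle. For a real polynomial $g(n)=\sum_{j=1}^d\beta_jn^j$, put
\[
S_N=\frac1{\sqrt N}\sum_{n\le N}f(n)e(g(n)),\qquad e(x)=\exp(2\pi ix).
\]
Wang \cite{Wang} proved that $\E|S_N|^{2s}$ is close to the Gaussian moment $s!$ unless the $\beta_j$ are well approximable. We ask how large the non-Gaussian part of the moment really is.

The moment is an exponential sum over
\[
V_s=\{(\vec n,\vec m)\in([1,N]\cap\mathbb Z)^{2s}: n_1\cdots n_s=m_1\cdots m_s\}.
\]
The Gaussian part comes from the \emph{diagonal} points, where $\vec m$ is a permutation of $\vec n$. Cancelling equal pairs from any other point leaves a point of one of the sets
\[
V_s^*=\{(\vec n,\vec m)\in V_s:\ n_i\ne m_j\text{ for all }i,j\}.
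\]
Averaging over the coefficients of $g$ leads to a Diophantine problem. Let $E$ be a finite non-empty set of positive integers, and let $\cN_{s,E}(N)$ be the number of points of $V_s^*$ satisfying
\begin{equation}\label{system}
n_1^j+\cdots+n_s^j=m_1^j+\cdots+m_s^j\qquad(j\in E).
\end{equation}
Our main result evaluates this number.

\begin{theorem}[Asymptotic formula]\label{main}
Let $D=\sum_{j\in E}j$. There is an integer $s_0(E)$, with $s_0(\{1\})=5$, such that for every $s\ge s_0(E)$,
\[
\cN_{s,E}(N)=N^{s-D}P(\log N)+O(N^{s-D-\eta}).
\]
Here $\eta=\eta(s,E)>0$, and $P=P_{s,E}$ is a polynomial of degree $(s-1)^2$ with positive leading coefficient.
\end{theorem}

For $E=\{1\}$ the equations define a hypersurface of degree $s$ in only $2s-1$ variables. This is too few for the classical circle method, even with square-root cancellation on the minor arcs. The formula has the shape predicted by Manin's conjecture, although we do not compare the leading coefficient with Peyre's constant.

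Some lower bound on $s$ is necessary. For $s=3$ and $E=\{1\}$ the variety is the Segre cubic, where the count has order $N^2(\log N)^5$ by Vaughan and Wooley \cite{VW}. De la Bret\`eche \cite{dlB07} proved Manin's conjecture for that cubic. For $s=4$ we obtain the expected upper bound up to $N^\eps$, but no asymptotic formula.

Let $\cE_s(N)$ be the number of non-diagonal points of $V_s$ with $\sum n_i=\sum m_i$.

\begin{theorem}[Paucity]\label{paucity}
\begin{enumerate}
\item For every fixed $s$ we have $\cE_s(N)\ll N^{s-1+\eps}$.
\item Uniformly for $2\le s\le\log N$ we have $\cE_s(N)\le N^{s-1/16}(\log N)^{O(s^2)}$.
\end{enumerate}
\end{theorem}

By Theorem~\ref{main}, the exponent $s-1$ cannot be lowered. In the earlier bounds known to us the saving tends to zero as $s$ grows. Benatar, Nishry and Rodgers \cite[\S3.2]{BNR}, using a method from \cite[\S8]{VW}, obtain $N^{s-1/(6s)}(\log N)^{O(s^2)}$. They deduce that
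\[
\mathfrak m_s=\int_0^1\Bigl|N^{-1/2}\sum_{n\le N}f(n)e(n\theta)\Bigr|^{2s}d\theta
\]
is close to $s!$ in mean square for $s\le c(\log N/\log\log N)^{1/3}$. They show that this fails for $s\ge C(\log N/\log\log N)^{1/2}$, and suggest that $1/2$ is the correct exponent (see Theorem~1.4 of \cite{BNR} and the remarks after it). We confirm this for the Steinhaus moments $\mathfrak m_s$.

\begin{coro}[Gaussian range]\label{range}
For fixed $s$ we have $\E|\mathfrak m_s-s!|^2\ll N^{-1+\eps}$. There is an absolute constant $c>0$ such that $\E|\mathfrak m_s-s!|^2\ll N^{-1/20}$ uniformly for $s\le c(\log N/\log\log N)^{1/2}$.
\end{coro}

The main input for Theorem~\ref{main} is a bound for each individual $g$. We state it using the smoothness norm of \cite{BT,Wang}.

\begin{definition}[Conductor]
Put $\|g\|_{C^\infty[N]}=\max_{1\le j\le d}N^j\|\beta_j\|$, where $\|\beta\|$ is the distance from $\beta$ to $\mathbb Z$. The \emph{conductor} of $g$ is
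\[
Q=Q(g;N)=\min_{q\ge1}\max\{q,\|qg\|_{C^\infty[N]}\}.
\]
\end{definition}
We always have $1\le Q\le N^d$. If $d=1$, Dirichlet's theorem gives $Q\le N^{1/2}$. Write
\[
W_s(g;N)=\sum_{(\vec n,\vec m)\in V_s^*}e\Bigl(\sum_{i=1}^s\bigl(g(n_i)-g(m_i)\bigr)\Bigr).
\]

\begin{theorem}[Off-diagonal bound]\label{pointwise}
For $d\ge1$ and $s\ge2$ there is an exponent $\kappa=\kappa(d,s)$ such that
\[
W_s(g;N)\ll N^s(\log N)^{(s-1)^2}Q^{-\kappa+\eps}
\]
for all $g$ of degree at most $d$. We have $\kappa(d,s)\ge c_ds$ for some $c_d>0$. Moreover $\kappa(1,s)\ge1$ for all $s\ge2$, $\kappa(1,4)\ge2$, and $\kappa(1,s)>2$ for $s\ge5$.
\end{theorem}

The essential point is that $\kappa$ grows with $s$, whereas the proof in \cite{Wang} extracts cancellation from one variable at a time. Theorem~\ref{pointwise} also sharpens the dichotomy of \cite{Wang}, by removing the restriction on the range and giving an explicit power of the logarithm.

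\begin{coro}\label{moments}
We have $\E|S_N|^{2s}=s!+O\bigl(Q^{-c}(\log N)^{(s-1)^2}\bigr)$ for all $g$ of degree at most $d$, where $c>0$ depends only on $d$. For $d=1$, any $c<1$ is admissible.
\end{coro}

Several ingredients come from earlier work. The matrix parameterisation goes back to \cite[\S8]{VW}, and summing over one matrix entry is the device used in \cite{BNR,Wang}. Lemma~\ref{general} follows the argument of \cite[\S3]{GTmob}, as adapted in \cite{Wang}. The first part of Lemma~\ref{contraction} is a known inequality; see \cite{MS}. On the major arcs we use multiple Dirichlet series, as in \cite{dlB01,HNR,HL}, with an algebraic step modelled on the theory of multivariate splines \cite{DM}. The new step is to treat all rows and columns of the matrix at once, as a product of operators in a well-chosen order.

\subsection{Notation}
Implied constants may depend on $d$, $s$, $E$ and $\eps$, except in statements declared uniform in $s$. The value of $\eps>0$ may change from line to line. The parameter $N\ge3$ is real, except in Corollary~\ref{range}, where it is an integer. For a matrix $T$, we write $\|T\|$ for its operator norm on $\ell^2$. This is at most its Hilbert--Schmidt norm.

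\section{Setup and moment formula}

Since $\E f(n)\overline{f(m)}=\mathbf 1_{n=m}$, we have
\[
U_s(g;N):=N^s\,\E|S_N|^{2s}=\sum_{(\vec n,\vec m)\in V_s}e\Bigl(\sum_i\bigl(g(n_i)-g(m_i)\bigr)\Bigr).
\]
We use three standard facts. By the divisor bound, each $\vec n$ extends to $O(N^\eps)$ points of $V_s$. By \cite{HNR,HL},
\begin{equation}\label{Vcount}
\#V_s\sim v_sN^s(\log N)^{(s-1)^2}\qquad\text{with }v_s>0.
\end{equation}
Finally, for the $s$-fold divisor function and $Y\ge3$, \cite[\S3.1]{BNR} gives
\begin{equation}\label{tau}
\sum_{n\le Y}\tau_s(n)^2\le Y(2\log Y)^{s^2-1}.
\end{equation}

\begin{lemma}[Moment formula]\label{formula}
With $W_0=1$ and $W_1=0$,
\[
U_s=\sum_{j=0}^s\binom sj^2(s-j)!\,N^{s-j}W_j+O(N^{s-1+\eps}).
\]
\end{lemma}
\begin{proof}
We may replace $N^{s-j}$ by $\lfloor N\rfloor^{s-j}$. The sum then runs over points of $V_s$ together with a matching of $s-j$ of the $n_i$ to equal coordinates of $\vec m$, such that the unmatched coordinates form a point of $V_j^*$. A point with no repeated entry in $\vec n$ and none in $\vec m$ occurs exactly once. There are $O(N^{s-1+\eps})$ other points, and each occurs $O(1)$ times.
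\end{proof}

\section{The matrix decomposition}

We first give a bijective form of the Vaughan--Wooley parameterisation.

\begin{lemma}[Matrix parameterisation]\label{param}
The formulas $n_i=\prod_ja_{ij}$ and $m_j=\prod_ia_{ij}$ give a bijection between the positive solutions of $n_1\cdots n_s=m_1\cdots m_s$ and the $s\times s$ matrices of positive integers with
\begin{equation}\label{coprime}
\gcd(a_{ij},a_{i'j'})=1\qquad\text{whenever }i<i'\text{ and }j>j'.
\end{equation}
\end{lemma}
\begin{proof}
Fix a prime $p$. Condition \eqref{coprime} says that the cells with $p\mid a_{ij}$ form a chain in the product order. Given a solution, cut $[0,v_p(n_1\cdots n_s)]$ into consecutive intervals $I_i$ of lengths $v_p(n_i)$, and also into consecutive intervals $J_j$ of lengths $v_p(m_j)$. The choice $v_p(a_{ij})=|I_i\cap J_j|$ has the required properties. Conversely, laying the exponents along a chain end to end shows that every admissible matrix arises in this way.
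\end{proof}

A \emph{box} is a set of matrices $H_{ij}\le a_{ij}<2H_{ij}$, where the $H_{ij}$ are powers of $2$ whose row and column products are at most $N$. There are at most $(3\log N)^{s^2}$ boxes, and they cover $V_s$. For each box we fix a doubly stochastic matrix $\xi=(\xi_{ij})$ with
\[
H_{ij}\le N^{\xi_{ij}} .
\]
To find one, start from $\log H_{ij}/\log N$ and repeatedly increase an entry whose row and column both have sum less than $1$. We call $\xi_{ij}$ the \emph{weight} of the cell $(i,j)$.

Sums over a box are estimated as follows. Consider finitely many \emph{nodes}, listed in some order, and finitely many \emph{indices}. Each index ranges over a finite set and belongs to exactly two nodes. It is \emph{outgoing} at the earlier node and \emph{incoming} at the later one. Let $T_v$ be a function of the indices of the node $v$, viewed as a matrix from the incoming indices to the outgoing ones.

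\begin{lemma}[Contraction]\label{contraction}
\begin{enumerate}
\item Summing over all indices, $\bigl|\sum\prod_vT_v\bigr|\le\prod_v\|T_v\|$.
\item Let $T$ have an index $a\in[1,2N]$. Form $T'=T\cdot c(\ell)\mathbf 1_{\ell\mid a}$, where $|c|\le1$ and $\ell$ is a new index, incoming or outgoing. Then $\|T'\|\ll N^\eps\|T\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sum in (1) is the composition of the operators $T_v\otimes\mathrm{Id}$, where the identity acts on the indices joining a node before $v$ to a node after $v$.

For (2), we may transpose and assume that $a$ is outgoing. If $\ell$ is outgoing, then $\|T'\psi\|_2^2\le\max\tau_2(a)\,\|T\psi\|_2^2$. If $\ell$ is incoming, then $T'\psi=\sum_{\ell\mid a}c(\ell)T\psi_\ell$, where $\psi_\ell$ is the slice of $\psi$ at $\ell$. Cauchy--Schwarz gives $\|T'\psi\|_2^2\le\max\tau_2(a)\sum_\ell\|T\psi_\ell\|_2^2$.
\end{proof}

\subsection{Proof strategy}
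We take the rows and columns of the matrix as nodes, and its entries as indices. Bounding every node by its Hilbert--Schmidt norm gives the trivial estimate $N^{s+\eps}$. A node with substantial incoming and outgoing weight is a bilinear form in $e(g(aA))$, and its operator norm saves a power of $Q$. If one entry dominates a row and a column, we merge these two nodes and sum over that entry, which also saves a power of $Q$. By Lemma~\ref{contraction} the savings multiply.

Section~\ref{dioph} proves the two estimates, and Section~\ref{minor} chooses the order of the nodes. This argument loses a factor $N^\eps$, which matters when $Q$ is small. Section~\ref{major} removes the loss by showing that, on a major arc, $N^{-s}W_s$ is essentially a polynomial in $\log N$. The coefficients of that polynomial can be bounded by taking $N$ to be a fixed power of $Q$.

\section{Diophantine estimates}\label{dioph}

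For $0\le\xi\le1$ put $L=2^sN^\xi$ and $M=2^sN^{1-\xi}$. Define
\begin{align*}
\cB(\xi)&=\bigl\|\bigl(e(g(aA))\mathbf 1_{aA\le N}\bigr)_{a\le L,\ A\le M}\bigr\|,\\
\Delta(\xi)&=\sum_{\substack{A,B\le M\\A\ne B}}\ \sum_{\ell\le L}\ \max_I\Bigl|\sum_{a\in I,\ \ell\mid a}e\bigl(g(aA)-g(aB)\bigr)\Bigr|^2,
\end{align*}
where $I$ runs over the subintervals of $[1,L]$. The trivial bounds are $\cB^2\ll N$ and $\Delta\ll N^2$. For $0\le\lambda\le1/2$ put
\[
t(\xi)=\min\{\xi,1-\xi,\lambda\},\qquad \phi(\xi)=\max\{\min(\xi,\lambda),\ \xi+2\lambda-1\}.
\]

\begin{lemma}[Linear phases]\label{linear}
If $g(n)=\theta n$ has conductor $Q=N^\lambda$, then
\[
\cB(\xi)^2\ll N^{1-t(\xi)+\eps},\qquad \Delta(\xi)\ll N^{2-\phi(\xi)+\eps}.
\]
\end{lemma}
\begin{proof}
Dirichlet's theorem gives a reduced fraction $b/q$ with $q\le N/Q$ and $|q\theta-b|<Q/N$. The definition of $Q$ forces $q\ge Q$. Since $|\theta-b/q|\le q^{-2}$, the points $h\theta$ are $1/(2q)$-separated modulo $1$ as $h$ runs over any interval of length $q/2$.

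Split $[1,M]$ into such intervals and apply the large sieve to each. Without the cutoff $aA\le N$, the squared norm is
\[
\ll(M/q+1)(L+q)\ll N/Q+L+M .
\]
On integers $aA\le LM$ the cutoff is an integral of $(aA)^{iy}$ against a measure of total variation $O(\log N)$. This proves the first bound.

For the second, put $h=\ell|A-B|$. The inner sum is $\ll\min(Z_h,\|h\theta\|^{-1})$, where $Z_h=\min(L,LM/h)$. Each $h$ comes from $O(MN^\eps)$ triples $(A,B,\ell)$. Hence
\[
\Delta\ll MN^\eps\sum_{1\le h\le LM}\min(Z_h,\|h\theta\|^{-1})^2 .
\]
By separation, the terms $h\le q/2$ contribute $\ll q\min(L,q)$ to this sum. A range $Y<h\le2Y$ with $Y\ge q/2$ contributes
\[
\ll(Y/q)(Z_Y^2+qZ_Y)\ll NZ_Y/q+N,
\]
and here $Z_Y\ll\min(L,N/q)$. Using $Q\le q\le N/Q$, we obtain
\[
\Delta\ll MN^\eps\Bigl(N+\frac NQ\min\Bigl(L,\frac NQ\Bigr)\Bigr)\ll N^{2+\eps}\Bigl(\frac1L+\min\Bigl(\frac1Q,\frac M{Q^2}\Bigr)\Bigr).
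\]
This is the claim, because $\xi+2\lambda-1\le\xi$.
\end{proof}

For higher degrees we quote the following. Passing from the binomial basis of \cite{BT} to monomials changes $q$ by a bounded factor.

\begin{theorem}[{Green--Tao \cite[Proposition~4.3, Lemma~4.5]{BT}}]\label{GT}
Let $p$ be a real polynomial of degree at most $d$, and let $0<\delta<1/2$.
\begin{enumerate}
\item If $|\sum_{n\le H}e(p(n))|\ge\delta H$, then $\|qp\|_{C^\infty[H]}\ll\delta^{-O_d(1)}$ for some $1\le q\ll\delta^{-O_d(1)}$.
\item Let $H$ exceed a sufficiently large power of $1/\delta$, depending on $d$. Suppose that $p(n)$ lies in an arc of length $\rho\le\delta/2$ modulo $1$ for at least $\delta H$ values $n\le H$. Then $\|qp\|_{C^\infty[H]}\ll\rho\delta^{-O_d(1)}$ for some $1\le q\ll\delta^{-O_d(1)}$.
\end{enumerate}
\end{theorem}

\begin{lemma}[Polynomial phases]\label{general}
There is $c=c(d)>0$ such that $\Delta(\xi)\ll N^2Q^{-c}$ for $\xi\ge1/4$, and $\cB(\xi)^2\ll NQ^{-c}$ for $1/4\le\xi\le3/4$.
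\end{lemma}
\begin{proof}
We may assume that $Q$ is large. Put $\delta=Q^{-c}$. All exponents $O(1)$ below depend only on $d$.

The terms $\ell>1/\delta$ contribute $O(\delta N^2)$ to $\Delta$. So do the remaining terms, unless for some $\ell\le1/\delta$ the maximum exceeds $\delta L$ for more than $\delta^2M^2$ pairs $(A,B)$. Suppose this happens. For each such pair, some initial segment has sum at least $\delta L/2$ in modulus. Apply Theorem~\ref{GT}(1) and absorb $\ell^d$ into $q$. This gives $1\le q\ll\delta^{-O(1)}$ with
\begin{equation}\label{weyl}
\|q\beta_j(A^j-B^j)\|\ll\delta^{-O(1)}L^{-j}\qquad(1\le j\le d).
\end{equation}
Let $C_1$ be large in terms of $d$. If $M\le\delta^{-C_1}$, the positive integer $q\prod_j|A^j-B^j|$ shows that $Q\ll\delta^{-O(1)}$.

If $M>\delta^{-C_1}$, then by pigeonholing, \eqref{weyl} holds with the same $q$ and $B$ for $\gg\delta^{O(1)}M$ values of $A$. Since $L\ge Q^{1/(4d)}$, Theorem~\ref{GT}(2) applies to $A\mapsto q\beta_jA^j$ when $c$ is small. It gives $q_j\ll\delta^{-O(1)}$ with $\|q_jq\beta_j\|\ll\delta^{-O(1)}N^{-j}$. The integer $qq_1\cdots q_d$ again shows that $Q\ll\delta^{-O(1)}$.

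In both cases $Q\ll Q^{O(c)}$, which is false for small $c$. This proves the bound for $\Delta$. Bounding $\|T\|^4$ by $\operatorname{tr}(T^*T)^2$ gives $\cB^4\le ML^2+\Delta$. As $ML^2\ll N^{7/4}$ and $Q\le N^d$, the second bound follows after decreasing $c$.
\end{proof}

\section{Estimates on the minor arcs}\label{minor}

The bound of this section holds for every $g$. It is efficient when $Q$ exceeds a small power of $N$.

\begin{proposition}\label{lossy}
We have $W_s(g;N)\ll N^{s+\eps}Q^{-\kappa}$, with exponents $\kappa$ as described in Theorem~\ref{pointwise}.
\end{proposition}

It suffices to treat one box. A \emph{schedule} consists of a set of \emph{merged} cells, no two in the same row or column, and an ordering of the following nodes. Each merged cell gives one node, consisting of its row and its column. Every other row or column is a \emph{single} node. Each unmerged cell then belongs to exactly two nodes. For a single node $v$, let $\omega_v$ be the total weight of the cells that it shares with earlier nodes.

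The \emph{basic schedule} is defined as follows. Merge every cell of weight greater than $1/2$, and list the nodes containing rows in their natural order. Insert each remaining column just after the first row at which its accumulated weight reaches $1/4$. Then every single column $v$ has $1/4\le\omega_v\le3/4$.

\subsection{The contribution of a box}

\begin{lemma}\label{box}
Fix a schedule. The contribution of the box to $W_s$ is $\ll N^\eps\prod_vK_v$, where
\[
K_v^2=\begin{cases}
\min\{N,\ \cB(\omega_v)^2+N^{\omega_v}+N^{1-\omega_v}\}&\text{if $v$ is single},\\
\Delta(\xi_{ij})+N^{2-\xi_{ij}}&\text{if $v$ comes from the merged cell $(i,j)$}.
\end{cases}
\]
\end{lemma}
\begin{proof}
\textbf{Step 1 (the indices).} Use Lemma~\ref{param}. Write each condition in \eqref{coprime} as
\[
\sum_\ell\mu(\ell)\mathbf 1_{\ell\mid a_{ij}}\mathbf 1_{\ell\mid a_{i'j'}} .
\]
We regard $\ell$ as a \emph{divisor index}, shared by the nodes containing rows $i$ and $i'$. For each unmerged cell write
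\[
\mathbf 1_{n_i\ne m_j}=1-\sum_{y\le N}\mathbf 1_{n_i=y}\mathbf 1_{m_j=y}.
\]
We regard $y$ as a \emph{value index}, shared by the nodes containing row $i$ and column $j$.

Multiplying out gives $O(1)$ sums of the form in Lemma~\ref{contraction}(1). The unmerged entries $a_{ij}$ are the other indices. The function $T_v$ contains $e(g(n_i))\mathbf 1_{n_i\le N}$ if $v$ contains row $i$, and $e(-g(m_j))\mathbf 1_{m_j\le N}$ if it contains column $j$. It also contains the factors involving its divisor and value indices. At a merged node we include $\mathbf 1_{n_i\ne m_j}$ and sum over $a_{ij}$. It remains to show that $\|T_v\|\ll N^\eps K_v$.

\smallskip\noindent\textbf{Step 2 (single nodes).} By Lemma~\ref{contraction}(2) we may remove the divisor indices. The Hilbert--Schmidt norm is then $O(N^{1/2})$. Let $a\le L$ and $A\le M$ be the products of the incoming and outgoing entries, where $L,M$ are as in Section~\ref{dioph} with $\xi=\omega_v$. Each product arises from $O(N^\eps)$ tuples of entries. If there is no value index, it follows that $\|T_v\|\ll N^\eps\cB(\omega_v)$.

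Suppose there is an outgoing value index $y$. Nonzero entries of $T_v$ have $y=aA$. So each choice of outgoing indices meets $O(N^\eps)$ nonzero entries, and each choice of incoming indices meets at most $M$. The Schur test gives $\|T_v\|^2\ll N^\eps M$. An incoming value index gives $N^\eps L$ in the same way.

\smallskip\noindent\textbf{Step 3 (merged nodes).} We use the Hilbert--Schmidt norm, and take $\xi=\xi_{ij}$ in the definition of $L,M$. Write $n_i=aA$ and $m_j=aB$, where $a=a_{ij}$. Then $A,B\le M$, and $n_i\ne m_j$ means $A\ne B$.

Suppose there is no value index. Then $a$ runs over the multiples of $\ell$ in a subinterval of $[1,L]$, where $\ell$ is the least common multiple of the divisor indices attached to $a$. Each triple $(A,B,\ell)$ with $\ell\le L$ comes from $O(N^\eps)$ nonzero entries of $T_v$. Hence $\|T_v\|^2\ll N^\eps\Delta(\xi_{ij})$.

If there is a value index, it determines $a$ from $A$ and $B$. So $T_v$ has $O(N^\eps LM^2)$ nonzero entries, each of modulus at most $1$. This gives $\|T_v\|^2\ll N^{2-\xi_{ij}+\eps}$.
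\end{proof}

Apply this with the basic schedule. The trivial sizes of the $K_v$ are $N^{1/2}$ for a single node and $N$ for a merged node, and their product is $N^s$. By Lemma~\ref{general}, each of the $s$ nodes containing a column saves a power of $Q$ depending only on $d$. This proves Proposition~\ref{lossy} with $\kappa=c_ds$.

\subsection{Choice of schedule for linear phases}

Now let $d=1$ and $Q=N^\lambda$. Define the \emph{gain} of a schedule by
\[
\Gamma=\sum_{v\text{ single}}t(\omega_v)+\sum_{(i,j)\text{ merged}}\phi(\xi_{ij}).
\]
Lemmas~\ref{linear} and~\ref{box}, with $\phi(\xi)\le\xi$, bound the contribution of the box by $N^{s-\Gamma/2+\eps}$. The next lemma therefore completes the proof of Proposition~\ref{lossy}.

\begin{lemma}\label{schedule}
For every doubly stochastic $\xi$ and every $\lambda\in[0,1/2]$ there is a schedule with $\Gamma\ge2\kappa\lambda$. Here $\kappa=1$ for $s=2,3$, $\kappa=2$ for $s=4$, and $\kappa=\kappa(s)>2$ for $s\ge5$.
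\end{lemma}
\begin{proof}
\textbf{Step 1 (an opening block).} Fix a column $j$ and a non-empty set of rows. Let $u$ be the total weight of the column in those rows, and let $\xi_0$ be the largest of these weights. Merge a cell attaining $\xi_0$, put its node first, and follow it by the other chosen rows. Each such row $i$ has incoming weight $\xi_{ij}\le1/2$, so it gains $\min(\xi_{ij},\lambda)$.

These nodes together gain at least $\phi(u)$. Indeed, if one of the other rows has $\xi_{ij}\ge\lambda$, they gain at least $2\lambda\ge\phi(u)$. Otherwise they gain $\phi(\xi_0)+u-\xi_0$, and $\phi$ is $1$-Lipschitz. Choosing all the rows gives $\Gamma\ge\phi(1)=2\lambda$, which settles $s=2,3$.

\smallskip\noindent\textbf{Step 2 (two blocks).} Let $s\ge4$. Choose two rows, and let $u_j$ be the total weight of column $j$ in them. Label the columns so that $u_1\ge\cdots\ge u_s$, and note that $\sum u_j=2$. Start the schedule with the block of column $1$ and these two rows. Continue with columns $2,\dots,s-1$. End with the block of column $s$ and the other rows, in reverse order. Then
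\begin{equation}\label{gain}
\Gamma\ge\phi(u_1)+\sum_{j=2}^{s-1}t(u_j)+\phi(1-u_s).
\end{equation}
We have $\phi(u)=2\lambda-t(u)$ for $u\ge1/2$, and $u_s\le1/2$. So if $u_1\ge1/2$, then
\begin{equation}\label{gain2}
\Gamma\ge4\lambda+\sum_{j=2}^{s-1}t(u_j)-t(u_1)-t(u_s).
\end{equation}
For $s=4$ we have $1-u_1\le u_2\le u_1$ and $u_4\le u_3\le1-u_4$. Thus $u_1\ge1/2$, $t(u_2)\ge t(u_1)$ and $t(u_3)\ge t(u_4)$. Hence $\Gamma\ge4\lambda$.

\smallskip\noindent\textbf{Step 3 ($s\ge5$).} If $\lambda\le1/4$, the basic schedule gains at least $s\lambda$. Suppose that $1/4\le\lambda\le1/2$. The best gain is a maximum of finitely many continuous functions of $(\xi,\lambda)$. By compactness it suffices to find, for each $(\xi,\lambda)$, a schedule with $\Gamma>4\lambda$.

For a permutation matrix, the basic schedule gains $2s\lambda$. Otherwise some row has two nonzero weights, so we can choose the two rows in Step~2 with $u_3>0$. Note that $t(u)\ge2\lambda u$ for $u\le1/2$. Also $u_{s-1}\le1/2$, so $t(u_{s-1})\ge t(u_s)$. There are three cases.

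If $u_1\le1/2$, then \eqref{gain} gives $\Gamma\ge2\lambda(2-u_s)+\lambda\ge(5-4/s)\lambda>4\lambda$.

If $u_2\ge1/2$, then $t(u_2)\ge t(u_1)$. Since $0<u_3\le2/3$, \eqref{gain2} gives $\Gamma\ge4\lambda+t(u_3)>4\lambda$.

If $u_1>1/2>u_2$, then
\[
\sum_{j=2}^{s-2}t(u_j)\ge2\lambda\,\frac{s-3}{s-1}(2-u_1)\ge\lambda(2-u_1)>\min(\lambda,1-u_1)=t(u_1).
\]
Again \eqref{gain2} gives $\Gamma>4\lambda$.
\end{proof}

\section{Estimates on the major arcs}\label{major}

Fix $q\ge1$, $\mathbf b\in\mathbb Z^d$ with $\gcd(q,b_1,\dots,b_d)=1$, and $\gamma\in\mathbb R^d$. Put
\[
g_N(n)=\sum_{j=1}^d\Bigl(\frac{b_j}q+\frac{\gamma_j}{N^j}\Bigr)n^j,\qquad R=q\max\{1,|\gamma_1|,\dots,|\gamma_d|\}.
\]

\begin{proposition}\label{expansion}
There are $C,\eta>0$, depending only on $d$ and $s$, and a polynomial $P_{q,\mathbf b,\gamma}$ of degree at most $(s-1)^2$, such that
\begin{equation}\label{Wexp}
W_s(g_N;N)=N^sP_{q,\mathbf b,\gamma}(\log N)+O(R^CN^{s-\eta})\qquad(N\ge3).
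\end{equation}
Its coefficients are $O(R^{-\kappa+\eps})$. Its coefficient of degree $(s-1)^2$ is
\begin{equation}\label{lead}
\lim_{N\to\infty}\frac{U_s(g_N;N)}{N^s(\log N)^{(s-1)^2}}\ge0.
\end{equation}
\end{proposition}

\begin{proof}
We first prove an expansion of the form \eqref{Wexp} for $U_s$. Write $X=\log N$.

\smallskip\noindent\textbf{Step 1 (smoothing).} Let $0<\delta<1/2$. Choose a smooth function $\rho$ with values in $[0,1]$, equal to $1$ on $[0,1-\delta]$ and to $0$ on $[1,\infty)$, with $\rho^{(k)}\ll_k\delta^{-k}$. Put $\psi(x)=\rho(x)e(\sum_j\gamma_jx^j)$ and $\Psi=e\bigl(\sum_{i,j}b_j(n_i^j-m_i^j)/q\bigr)$. Define
\[
G(X)=e^{-sX}\sum_{n_1\cdots n_s=m_1\cdots m_s}\Psi\prod_i\psi(n_ie^{-X})\overline{\psi(m_ie^{-X})}.
\]
The divisor bound gives
\begin{equation}\label{smooth}
N^{-s}U_s(g_N;N)=G(X)+O\bigl((\delta+N^{-1})N^\eps\bigr).
\end{equation}
For $1/4\le\Re w\le1$, the Mellin transforms $\widetilde\psi(w)$ and $\widetilde{\overline\psi}(w)$ are $\ll_k(R/\delta)^k|w|^{-k}$ for every $k$.

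Introduce variables $w_i,w_j'$, and put $z_{ij}=w_i+w_j'-1$ and $z=\sum w_i+\sum w_j'-s$. By Mellin inversion and Lemma~\ref{param},
\begin{equation}\label{mellin}
G^{(r)}(X)=\frac1{(2\pi i)^{2s}}\int z^re^{zX}Z\prod_i\widetilde\psi(w_i)\widetilde{\overline\psi}(w_i')\,d\mathbf w\,d\mathbf w',
\qquad Z=\sum_{a}\Psi\prod_{i,j}a_{ij}^{-1-z_{ij}}.
\end{equation}
All variables have real part $9/16$, and $a$ runs over the matrices satisfying \eqref{coprime}.

\smallskip\noindent\textbf{Step 2 (continuation).} Remove each condition in \eqref{coprime} by a M\"obius sum over a variable $\ell$. Let $h_{ij}$ be the least common multiple of the variables attached to the cell $(i,j)$. Splitting $a_{ij}/h_{ij}$ into classes modulo $q$ gives
\[
Z=\sum_{\boldsymbol\ell}\prod\mu(\ell)\sum_{1\le k_{ij}\le q}\Psi\bigl((h_{ij}k_{ij})\bigr)\prod_{i,j}(qh_{ij})^{-1-z_{ij}}\zeta\Bigl(1+z_{ij},\frac{k_{ij}}q\Bigr),
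\]
where $\zeta$ is the Hurwitz zeta function. A prime dividing some $\ell$ divides at least two of the $h_{ij}$. For $\Re z_{ij}\ge-1/4$, the sum over $\boldsymbol\ell$ is therefore dominated by $\prod_p(1+O(p^{-3/2}))$. Hence $Z\prod z_{ij}$ is holomorphic in the region $|\Re z_{ij}|<1/4$, and is $\ll q^{O(1)}\prod(1+|z_{ij}|)^2$ there.

\smallskip\noindent\textbf{Step 3 (a high derivative is small).} For $I,J\subseteq\{1,\dots,s\}$ with $|I|+|J|=s+1$, put $\Pi_{I,J}=\prod_{i\in I,j\in J}z_{ij}$. At a common zero of all the $\Pi_{I,J}$, every block $I\times J$ contains a cell with $z_{ij}=0$. By the Frobenius--K\H{o}nig theorem there is then a permutation $\pi$ with $z_{i\pi(i)}=0$ for all $i$. Thus $z=\sum_iz_{i\pi(i)}=0$. The Nullstellensatz gives $r=r(s)$ and polynomials $p_{I,J}(\mathbf w,\mathbf w')$ such that
\[
z^r=\sum_{I,J}p_{I,J}\Pi_{I,J}.
\]
Insert this in \eqref{mellin}. In the term $(I,J)$, the poles belonging to $I\times J$ have been cancelled. Move its contours to
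\[
\Re w_i=\frac12+\frac1{32s}\mp\frac1{16},\qquad \Re w_j'=\frac12+\frac1{32s}\mp\frac1{16},
\]
with the minus sign exactly when $i\in I$, or $j\in J$, respectively. Along the straight path to these contours we have $|\Re z_{ij}|<1/4$ for all cells, and $\Re z_{ij}\ge1/(16s)$ outside $I\times J$. So no pole is crossed. On the new contours $\Re z=-1/16$.

It follows that $G^{(r)}(X)\ll(R/\delta)^Ce^{-X/16}$ for some $C\ge1$. Integrating $r$ times from infinity shows that $G(X)$ is a polynomial of degree less than $r$, plus $O((R/\delta)^Ce^{-X/16})$.

\smallskip\noindent\textbf{Step 4 (removing the smoothing).} For $K=1,2,4,\dots$ take $\delta=\frac12e^{-K/(32C)}$, and call the resulting polynomial $P_K$. By \eqref{smooth} there is $\eta>0$ with
\[
N^{-s}U_s(g_N;N)=P_K(X)+O(R^Ce^{-2\eta K})\qquad(K\le X\le4K).
\]
So $P_K-P_{2K}\ll R^Ce^{-2\eta K}$ on $[2K,4K]$. Since the degree is bounded, the same holds on $[0,4K]$. By telescoping, the $P_K$ converge to a polynomial $P^U$, and
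\[
N^{-s}U_s(g_N;N)=P^U(X)+O(R^CN^{-\eta}).
\]
By \eqref{Vcount}, $P^U$ has degree at most $(s-1)^2$. Lemma~\ref{formula} and induction on $s$ now give \eqref{Wexp}. The terms $j<s$ in that lemma have smaller degree, so the coefficient of degree $(s-1)^2$ is \eqref{lead}.

\smallskip\noindent\textbf{Step 5 (the coefficients).} We claim that $Q(g_N;N)\ge R$ when $N\ge3R^3$. Suppose that $q'<R$ and $\|q'g_N\|_{C^\infty[N]}<R$. Then $\|q'b_j/q\|\le2R^2/N<1/q$ for every $j$, so $q\mid q'$. It follows that $\|q'g_N\|_{C^\infty[N]}=q'\max|\gamma_j|$. Hence $\max\{q',\|q'g_N\|_{C^\infty[N]}\}\ge R$, a contradiction.

Take $K=C'\log(3R)$ with $C'$ large in terms of $d,s$. For $K\le X\le2K$, Proposition~\ref{lossy} and \eqref{Wexp} give
\[
P_{q,\mathbf b,\gamma}(X)\ll e^{\eps X}R^{-\kappa}+R^Ce^{-\eta X}\ll R^{-\kappa+\eps}.
\]
Since $K\ge1$ and the degree is bounded, the coefficients satisfy the same bound.
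\end{proof}

\section{Conclusion of the proof}

Fix $0<c_1<1/4$ with $c_1(C+\kappa)\le\eta$, where $C,\eta$ come from Proposition~\ref{expansion}.

\begin{proof}[Proof of Theorem~\ref{pointwise} and Corollary~\ref{moments}]
If $Q>N^{c_1}$, use Proposition~\ref{lossy}. Otherwise let $q$ attain the minimum defining $Q$, and let $b_j$ be a nearest integer to $q\beta_j$. Minimality gives $\gcd(q,\mathbf b)=1$. Then $g=g_N$ for some $\gamma$ with $R=Q$, and Proposition~\ref{expansion} gives the theorem. The corollary follows from the theorem and Lemma~\ref{formula}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $d=\max E$ and $k=|E|$, and take $\beta_j=0$ for $j\notin E$. Orthogonality gives
\[
\cN_{s,E}(N)=\int_{(\mathbb R/\mathbb Z)^E}W_s(g;N)\,d\boldsymbol\beta .
\]
A union bound over $q\le Y$ shows that
\begin{equation}\label{measure}
\operatorname{meas}\{\boldsymbol\beta:Q\le Y\}\ll Y^{k+1}N^{-D}.
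\end{equation}
Choose $s_0$ so that $\kappa(d,s)>k+1$ for $s\ge s_0$. For $E=\{1\}$ we may take $s_0=5$.

By Proposition~\ref{lossy} and a dyadic decomposition, the minor arcs $Q>N^{c_1}$ contribute
\begin{equation}\label{tail}
O\bigl(N^{s-D-c_1(\kappa-k-1)+\eps}\bigr).
\end{equation}
For large $N$, the major arcs $Q\le N^{c_1}$ are parameterised bijectively by the triples $(q,\mathbf b,\gamma)$ with $R\le N^{c_1}$. Here $\mathbf b\in(\mathbb Z/q\mathbb Z)^E$ satisfies $\gcd(q,\mathbf b)=1$, $\gamma\in\mathbb R^E$, and $d\boldsymbol\beta=N^{-D}d\gamma$. The triples with $R\le Y$ have total measure $O(Y^{k+1})$.

Integrate \eqref{Wexp} over the major arcs. The error term contributes $O(N^{s-D-\eta+c_1(C+k+1)})$, which is within \eqref{tail}. By the bound on the coefficients,
\[
P=\sum_{q\ge1}\ \sum_{\substack{\mathbf b\bmod q\\\gcd(q,\mathbf b)=1}}\int_{\mathbb R^E}P_{q,\mathbf b,\gamma}\,d\gamma
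\]
converges absolutely, and including the triples with $R>N^{c_1}$ again costs \eqref{tail}. This proves the asymptotic formula, with $\deg P\le(s-1)^2$.

By \eqref{lead}, every triple contributes a non-negative amount to the coefficient of degree $(s-1)^2$. If $q=1$ and $\gamma$ is small, every term of $U_s$ has real part at least $1/2$. By \eqref{Vcount}, the limit \eqref{lead} is then at least $v_s/2$. So the coefficient is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{paucity}]
Write $\cN_j=\cN_{j,\{1\}}(N)$. A pair of numbers is determined by its sum and product, so $\cN_1=\cN_2=0$. Cancelling equal pairs gives
\begin{equation}\label{cancel}
\cE_s(N)\le s!^2\sum_{j=3}^sN^{s-j}\cN_j .
\end{equation}
We have $\cN_3\ll N^2(\log N)^5$ by \cite{VW,dlB07}. For $j\ge4$, Proposition~\ref{lossy} with $\kappa\ge2$, together with \eqref{measure}, gives $\cN_j\ll N^{j-1+\eps}$. This proves (1).

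For (2), all constants below are absolute. By \eqref{cancel} it suffices to bound the contribution of one box to $\cN_s$ by $N^{s-1/16}(\log N)^{O(s^2)}$. Suppose first that some $\xi_{ij}>1/2$. The linear equation determines $a_{ij}$ from the other entries, since its coefficient is nonzero when $n_i\ne m_j$. So the count is at most $N^{s-1/2}$.

Otherwise, discard all conditions except the box and the linear equation. The count is at most
\[
\int_0^1\sum_ae\Bigl(\theta\sum_i(n_i-m_i)\Bigr)d\theta .
\]
Apply Lemma~\ref{contraction}(1) with the basic schedule, in which no cell is merged. Every node has Hilbert--Schmidt norm at most $N^{1/2}$.

Let $T_\theta$ be the matrix of column $1$, and define $L,M$ using its incoming weight $\omega\in[1/4,3/4]$. Its entries are $e(-\theta aA)$, indexed by tuples with products $a\le L$ and $A\le M$. The integral $\int_0^1\operatorname{tr}(T_\theta^*T_\theta)^2d\theta$ counts quadruples of tuples with $(a-a')(A-A')=0$. By \eqref{tau},
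\[
\int_0^1\|T_\theta\|^4d\theta\le M^2\sum_{a\le L}\tau_s(a)^2+L^2\sum_{A\le M}\tau_s(A)^2\le N^{7/4}(\log N)^{O(s^2)}.
\]
H\"older's inequality bounds the count by $N^{s-1/2+7/16}(\log N)^{O(s^2)}$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{range}]
The diagonal points give $\E\mathfrak m_s\ge s!(1-s^2/N)$. The quantity $N^{2s}\E\mathfrak m_s^2$ counts points of $V_{2s}$ whose sums agree separately on the first $s$ and on the last $s$ coordinates. At most $\cE_{2s}(N)$ of them are non-diagonal.

A diagonal point is given by $\vec n$ and a permutation. The permutations preserving the two halves contribute at most $s!^2N^{2s}$. Every other permutation imposes a non-trivial linear condition on $\vec n$, so these contribute at most $(2s)!N^{2s-1}$. Therefore
\[
\E|\mathfrak m_s-s!|^2\le\frac{(2s)!+2s^2s!^2}N+\frac{\cE_{2s}(N)}{N^{2s}} .
\]
Both claims follow from Theorem~\ref{paucity}, since $(\log N)^{O(s^2)}=N^{O(c^2)}$ in the stated range.
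\end{proof}

\begin{thebibliography}{99}
\bibitem{BNR} J. Benatar, A. Nishry and B. Rodgers, Moments of polynomials with random multiplicative coefficients, \emph{Mathematika} 68 (2022), 191--216.
\bibitem{dlB01} R. de la Bret\`eche, Estimation de sommes multiples de fonctions arithm\'etiques, \emph{Compositio Math.} 128 (2001), 261--298.
\bibitem{dlB07} R. de la Bret\`eche, R\'epartition des points rationnels sur la cubique de Segre, \emph{Proc. London Math. Soc.} (3) 95 (2007), 69--155.
\bibitem{DM} W. Dahmen and C. A. Micchelli, The number of solutions to linear Diophantine equations and multivariate splines, \emph{Trans. Amer. Math. Soc.} 308 (1988), 509--532.
\bibitem{BT} B. Green and T. Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, \emph{Ann. of Math.} 175 (2012), 465--540.
\bibitem{GTmob} B. Green and T. Tao, The M\"obius function is strongly orthogonal to nilsequences, \emph{Ann. of Math.} 175 (2012), 541--566.
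\bibitem{HNR} A. J. Harper, A. Nikeghbali and M. Radziwi\l\l, A note on Helson's conjecture on moments of random multiplicative functions, in \emph{Analytic Number Theory}, Springer, 2015, 145--169.
\bibitem{HL} W. Heap and S. Lindqvist, Moments of random multiplicative functions and truncated characteristic polynomials, \emph{Q. J. Math.} 67 (2016), 683--714.
\bibitem{MS} J. A. Mingo and R. Speicher, Sharp bounds for sums associated to graphs of matrices, \emph{J. Funct. Anal.} 262 (2012), 2272--2288.
\bibitem{VW} R. C. Vaughan and T. D. Wooley, On a certain nonary cubic form and related equations, \emph{Duke Math. J.} 80 (1995), 669--735.
\bibitem{Wang} X. Wang, Moments of random multiplicative functions with polynomial coefficients, arXiv:2609.35187 (2026).
\end{thebibliography}
\end{document}
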